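\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[left=3cm,right=3cm,top=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\LG}{\widetilde{LG}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\U}{U}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[subsection]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
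\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\title{A conformal connection on the spinor bundle on loop space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We construct a conformal connection on the spinor bundle on the loop space of a string manifold, a structure proposed by Stolz and Teichner. Given a geometric string structure, it assigns to each conformal spin surface in the manifold a vacuum vector in the fibres over the boundary loops. This vector is canonical up to a line that depends on the surface alone. The vacuum vectors vary smoothly, are equivariant under reparametrizations, and glue along circles. They also glue along intervals, in every genus, and the gluing map is the Connes fusion product of Kristel and Waldorf. The proof combines a flat connection on the space of gauge fields with an energy inequality for free fermions.
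\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this article is to equip the spinor bundle on the loop space of a string manifold with a conformal connection, and to show that the Connes fusion product is the gluing law of this connection along intervals. Such a connection was announced by Stolz and Teichner in their 2005 draft \cite[Definition 3 and Theorem 4]{ST}. Throughout, $M$ is a Riemannian spin manifold of dimension $d\geq 5$ with $\frac12p_1(M)=0$. We fix a geometric string structure on $M$; one always exists \cite{WalCS}.

From these data, Kristel and Waldorf obtain a Fock space bundle $\F(LM)$ on the loop space and a bundle $\mathcal N$ of von Neumann algebras on the path space. Their main theorem \cite[Theorem 5.3.1]{KW} provides unitary intertwiners
\[
\chi_{\beta_1,\beta_2,\beta_3}:\F(LM)_{\beta_1\cup\beta_2}\boxtimes_{\mathcal N_{\beta_2}}\F(LM)_{\beta_2\cup\beta_3}\to\F(LM)_{\beta_1\cup\beta_3}
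\]
for paths with common endpoints. Ludewig proved that, conversely, a spinor bundle with a fusion product exists only on a string manifold \cite[Theorem B]{Lud}. Kristel, Ludewig and Waldorf identified the resulting stringor bundle as an associated 2-Hilbert bundle \cite{KLW}. These results concern loops and paths, and assign nothing to surfaces. The connection is named as a missing step in \cite{KW}, and is explicitly left aside in \cite{Lud}.

Our main result (Theorem \ref{main}) extends the fusion product to surfaces. Let $\Sigma$ be a compact Riemann surface with a spin structure and parametrized boundary, and let $\Gamma:\Sigma\to M$ be a smooth map with boundary loops $\gamma_1,\dots,\gamma_n$. We construct a linear map
\[
\V(\Sigma,\Gamma):\Li(\Sigma)\to\F(LM)_{\gamma_1}\otimes\dots\otimes\F(LM)_{\gamma_n}.
\]
The line $\Li(\Sigma)$ is the conformal anomaly of $d$ free fermions, and involves neither $M$ nor $\Gamma$. If $\Sigma$ has no closed component, then $\V(\Sigma,\Gamma)$ is an isomorphism onto the line annihilated by the holomorphic spinors with values in $\Gamma^*TM$. These maps depend smoothly on $(\Sigma,\Gamma)$, are equivariant under reparametrizations of the boundary, and glue along circles. Moreover, if $\Sigma$ is the union of two surfaces of any genus that overlap in a disc $D$, a thickened interval, then
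\[
\V(\Sigma)=\chi\big(\V(\Sigma_1)\boxtimes_{\V(D)}\V(\Sigma_2)\big).
\]
The right-hand side is Connes fusion relative to the vector $\V(D)$, and part of the theorem is that $\V(\Sigma_1)$ is a bounded vector relative to $\V(D)$. In particular, cylinders give a parallel transport, and the pair of pants is computed from two parallel transports and $\chi$.

The construction has three ingredients:
\begin{enumerate}[(1)]
\item The vacuum lines form a line bundle over the space of gauge fields on $\Sigma$, and the Ward identity defines a flat connection on it (Proposition \ref{ward}). This normalizes the vacuum vectors without any regularized determinant.
\item When a boundary arc moves outwards, the vacuum vector obeys an evolution equation that is local, including its scalar term. An energy inequality turns this equation into a bounded operator in the von Neumann algebra of the arc (Theorem \ref{interval}).
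\item The gauge anomaly of the vacuum vector cancels against that of the surface holonomy of the string connection (Proposition \ref{gauge}).
\end{enumerate}

Several parts have predecessors. Without a gauge field, the vacuum lines and their gluing along circles form Segal's free fermion theory \cite{Seg,Ten17}. Ludewig and Roos treat the gluing of the Clifford modules algebraically \cite{LR}. The Ward identity in (1) is classical, see \cite{Gaw}, and Fr\'echet subspaces of Fock space like ours appear in \cite{Ner}. Energy inequalities of the kind used in (2) are due to Fewster and Hollands \cite{FH}. The idea that partially thin annuli give elements of local algebras is due to Henriques. It was realized for free fermions by Tener \cite{Ten19}, using \cite{FH}, and for conformal nets by Henriques and Tener \cite{HT25}, see also \cite{HT26}. These works have no target manifold. For closed surfaces, the cancellation of the anomaly by a geometric string structure is a theorem of Bunke \cite{Bun}. What is new here is the construction for surfaces with boundary inside the spinor bundle, together with both gluing laws.

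We point out the scope of the result. Theorem \ref{main} fixes its own precise form of the axioms and does not follow \cite{ST} to the letter. All circles carry the bounding spin structure, since this is the one for which $\F(LM)$ is defined in \cite{KW}; periodic circles are not treated. We do not compare our normalization for closed surfaces with that of \cite{Bun}.

The article has the following structure. Section \ref{s2} collects the required facts about Fock space. Section \ref{s3} constructs the vacuum vectors in a gauge field and glues them along circles, and Section \ref{s4} glues them along intervals. Section \ref{s5} passes to the spinor bundle and proves the main result.

\section{The free fermions on the circle}\label{s2}

In this section we introduce a subspace of Fock space that contains all our vacuum vectors, and on which the operators we need are continuous. We write $G=\Spin(d)$ and $\g=\mathfrak{so}(d)$.

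\subsection{A nuclear rigging}\label{rigging}

Let $V$ be the Hilbert space of $2\pi$-antiperiodic, locally square integrable functions $\R\to\C^d$. It carries the bilinear form $(f,g)=\int_0^{2\pi}f\cdot g\,d\theta$. Let $L\subset V$ be the closed span of the functions $e^{-ir\theta}\xi$ with $r\in\{\frac12,\frac32,\dots\}$ and $\xi\in\C^d$. For $n$ circles we use $L^n\subset V^n$, and we denote by $P$ and $\bar P$ the orthogonal projections onto $L^n$ and onto its complex conjugate. The Fock space $\F_n$ of $L^n$ has a vacuum $\Omega$, a grading operator $\Pi$, and a Clifford multiplication $\psi$ with
\[
\psi(f)\psi(g)+\psi(g)\psi(f)=2(f,g),\qquad\psi(f)^*=\psi(\bar f),\qquad\psi(\bar Pf)\Omega=0.
\]
We put $\F=\F_1$ and identify $\F_n$ with $\F^{\otimes n}$ by the wedge product, so that $\psi(f,g)=\psi(f)\otimes1+\Pi\otimes\psi(g)$.

Let $N$ be the von Neumann algebra on $\F$ generated by the $\psi(f)$ with $f$ supported in $(0,\pi)$, the half circle that will carry the first of two paths. Then $\F$ is a standard form of $N$. The commutant $N'$, which is the algebra of right multiplications, is generated by the operators $\psi(f)\Pi$ with $f$ smooth and supported in $(\pi,2\pi)$; see \cite[\S15]{Was} and \cite[\S3.3]{KW}.

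Let $(e_i)$ be the orthonormal basis of $L^n$ given by the functions $(2\pi)^{-1/2}e^{-ir\theta}\xi$ on the individual circles, with $\xi$ in the standard basis. Put $w_i=2+r$. For a finite set $S$ of indices, let $e_S\in\F_n$ be the ordered wedge product and let $w_S=\prod_{i\in S}w_i$.

\begin{definition}
$\E_n\subset\F_n$ is the Fr\'echet space of all vectors $v=\sum v_Se_S$ for which $\|v\|_k:=\sum|v_S|w_S^k$ is finite for every $k\geq0$.
\end{definition}

This space is nuclear, and it lies in the projective tensor product of $n$ copies of $\F$. The operators $\psi(e_i)$ and $\psi(\bar e_i)$ have norm at most $\sqrt2w_i^k$ for $\|\cdot\|_k$. Hence $\psi(f)$ acts continuously on $\E_n$ when $f$ is smooth. The products $\prod_{i\leq m}\frac12\psi(\bar e_i)\psi(e_i)v$ converge in $\E_n$ to $v_\emptyset\Omega$. It follows that every non-zero closed subspace invariant under these $\psi(f)$ contains $\Omega$, and so equals $\E_n$. A continuous operator commuting with these $\psi(f)$ preserves $\C\Omega$, and so is a scalar.

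We consider operators on $V^n$ of the form $B=v\partial_\theta+\frac12v'+\eps$, where $v$ and $\eps$ are smooth periodic functions with values in $\C$ and $\g_\C$. They are skew for the bilinear form. We define
\[
Q(B)=\tfrac14\sum_\varphi{:}\psi(B\varphi)\psi(\bar\varphi){:}\,,
\]
where $\varphi$ runs through all $e_i$ and $\bar e_i$, and the colons denote subtraction of the vacuum expectation value. The blocks $PB\bar P$ and $\bar PBP$ are smoothing, i.e., they have rapidly decreasing matrix entries. Further, $\sum_j|\langle Be_i,e_j\rangle|w_j^k\leq C_kw_i^{k+1}$, and $\sum_{i\in S}w_i\leq w_S$. Thus $\|Q(B)v\|_k\leq C_k'\|v\|_{k+1}$, with constants controlled by finitely many derivatives of the coefficients of $B$. The operator $Q(B)$ is even, its formal adjoint is $Q(B^*)$, and the Clifford relations give
\begin{equation}\label{comm}
[Q(B),\psi(f)]=\psi(Bf),\qquad[Q(B),Q(B')]=Q([B,B'])+\omega(B,B'),
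\end{equation}
where $\omega(B,B')=\frac12\tr(\bar PBPB'-\bar PB'PB)$. Evaluating on Fourier modes, we find
\[
\omega(\eps,\eta)=\kappa\oint\tr(\eps\,d\eta),\qquad\kappa:=\frac i{4\pi}.
\]
The cocycle $\omega$ is local. Indeed, if $B$ and $B'$ have disjoint supports, then $BPB'=-B\bar PB'$ is smoothing, and $\omega(B,B')=0$ by cyclicity of the trace.

Finally, let $r(\theta)=-\theta$, and put $f^r=-i\,f\circ r$ for $f\in V$. We define a bounded bilinear form $\bb$ on $\F$ by $\bb(e_S\otimes e_T)=\delta_{ST}$ for even $|S|$ and $\bb(e_S\otimes e_T)=i\delta_{ST}$ for odd $|S|$. It is an even continuous functional on $\E_2$, and
\begin{equation}\label{pairing}
\bb\circ\psi(f,f^r)=0,\qquad\bb\circ Q(\eps,\eps\circ r)=0.
\end{equation}
The first relation is checked on basis vectors, and it determines $\bb$ up to a scalar. By \eqref{comm}, the functional $\bb\circ Q(\eps,\eps\circ r)$ also satisfies the first relation. It vanishes on $\Omega$, which gives the second.

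\subsection{Lagrangians and vacuum vectors}

We call $W\subset V^n$ a \emph{smooth Lagrangian} if $W$ is its own orthogonal complement for the bilinear form, and is the range of an idempotent $C$ with $C-\bar P$ smoothing. A family of these is smooth if the kernel of $C-\bar P$ can be chosen smooth in all variables.

\begin{lemma}\label{vacuum}
Let $W$ be a smooth Lagrangian.
\begin{enumerate}[(a)]
\item The vectors in $\F_n$ annihilated by $\psi(W)$ form a line, which is homogeneous and lies in $\E_n$. In a smooth family these lines are locally spanned by smooth maps into $\E_n$.
\item Let $Z$ span this line. After replacing finitely many $e_i$ by $\bar e_i$, one obtains a system $(e_i')$ such that
\[
e_S\mapsto z_S:=2^{-m/2}\psi(e'_{i_1})\cdots\psi(e'_{i_m})Z,\qquad S=\{i_1<\dots<i_m\},
\]
defines a topological automorphism of $\E_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a finite set $T$, let $(e_i')$ arise by conjugating the $e_i$ with $i\in T$, and let $L'$ be its closed span. The space $W\cap L'$ is finite-dimensional, since $C-\bar P$ is compact. Choose $T$ so that its dimension is minimal. Suppose that $w\in W\cap L'$ has a non-zero $e_i'$-coefficient, and let $L''$ arise from $L'$ by conjugating $e_i'$. Pairing with $w$ shows that elements of $W\cap L''$ have no $\bar e_i'$-component. So $W\cap L''$ is a proper subspace of $W\cap L'$, a contradiction. Hence $W\cap L'=0$.

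The orthogonal projection onto $W$ is $p=C(1+C-C^*)^{-1}$, so $p-\bar P$ is smoothing. Let $P'$ be the orthogonal projection onto $L'$. Then $p+P'$ is injective and differs from $1$ by a smoothing operator. It is therefore invertible, with an inverse of the same kind. Thus $W$ is the graph of the skew smoothing operator $K=-P'(p+P')^{-1}:\bar L'\to L'$.

The operator $q=\frac14\sum\psi(K\bar e_i')\psi(e_i')$ is bounded for each norm $\|\cdot\|_k$. It commutes with $\psi(L')$, and $e^q\psi(f)e^{-q}=\psi(f+Kf)$ for $f\in\bar L'$. So $Z=e^qe_T$ is annihilated by $\psi(W)$. It is unique up to a scalar because the Fock representation is irreducible. In a family, the same $T$ works for nearby parameters, and $K$ varies smoothly. Finally, $z_S=\pm e^qe_{S\triangle T}$, which proves (b).
\end{proof}

\subsection{An energy inequality}

The following is a version of the inequality of \cite{FH} with a gauge field.

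\begin{lemma}\label{energy}
Let $B=v\partial_\theta+\frac12v'-2if\alpha$ on $V$, where $f=-\operatorname{Im}v\geq0$ and $\alpha$ is smooth with values in $\g_\C$. Then
\[
\operatorname{Re}\langle Q(B)\xi,\xi\rangle\leq C\|\xi\|^2\qquad(\xi\in\E_1),
\]
where $C$ depends only on bounds for $f$, $f''$ and $\alpha$.
\end{lemma}

\begin{proof}
Replacing $f$ by $f+\delta$ and letting $\delta\to0$, we may assume $f>0$. The Hermitian part of $B$ is $\sqrt fD\sqrt f$, where $D=-i(\partial_\theta+2\alpha_1)$ and $\alpha_1\in\g$ is the real part of $\alpha$. Diagonalizing the holonomy of $2\alpha_1$ gives an orthonormal eigenbasis of $D$ of the form $e^{ir\theta}y_l$, with $r\in\Z+\frac12$ and $1\leq l\leq d$. The eigenvalues are $r+\mu_l$ with $|\mu_l|\leq\frac12$, and the periodic functions $y_l$ are bounded in $C^1$ in terms of $\sup|\alpha|$. Put $g_{r,l}=e^{ir\theta}\sqrt fy_l$.

For $\xi\in\E_1$, the form $\langle{:}\psi(g)\psi(\bar h){:}\,\xi,\xi\rangle$ in $(g,h)$ has a smooth kernel. We may therefore compute its trace against $\sqrt fD\sqrt f$ in this eigenbasis:
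\[
\operatorname{Re}\langle Q(B)\xi,\xi\rangle=\tfrac14\sum_{r,l}(r+\mu_l)\,\langle{:}\psi(g_{r,l})\psi(\bar g_{r,l}){:}\,\xi,\xi\rangle.
\]
For any $g$ we have
\[
{:}\psi(g)\psi(\bar g){:}\;=\;2\|Pg\|^2-\psi(g)^*\psi(g)\;=\;\psi(g)\psi(g)^*-2\|\bar Pg\|^2.
\]
We use the first expression for $r>0$ and the second for $r<0$. This bounds the sum by
\[
\tfrac12\|\xi\|^2\sum_l\sum_{r>0}(r+\tfrac12)\big(\|Pg_{r,l}\|^2+\|\bar Pg_{-r,l}\|^2\big).
\]
The $m$-th Fourier coefficient of $\sqrt fy_l$ contributes only when $r<|m|$, hence with total weight at most $m^2$. So the bound is at most $\frac12\|\xi\|^2\sum_l\|(\sqrt fy_l)'\|^2$. It remains to note that $(f')^2\leq2f\sup|f''|$ for every non-negative periodic $f$, which bounds $(\sqrt f)'$.
\end{proof}

\section{Free fermions on surfaces}\label{s3}

In this section we attach a vacuum vector to a surface with a gauge field. The manifold $M$ plays no role until Section \ref{s5}.

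\subsection{Boundary values of holomorphic spinors}

By a \emph{surface} $\Sigma$ we mean a compact Riemann surface with smooth boundary and a spin structure $K^{1/2}$. Its $n$ boundary circles are ordered. Each has an orientation-preserving parametrization $p$, lifted to an isomorphism with the bounding spin structure of $S^1$. A section $h(z)dz^{1/2}$ of $K^{1/2}\otimes\C^d$ then has a boundary value $h(p(\theta))p'(\theta)^{1/2}$ in $V^n$. A smooth family of surfaces is one in which the complex structure and the parametrizations vary smoothly.

We call $\Sigma$ \emph{bordered} if it has no closed component. It then lies in an open spin Riemann surface $X$, and each \emph{gauge field} $a\in\Omega^{0,1}(\Sigma,\g_\C)$ extends to $X$. By Grauert's theorem \cite{Gra}, holomorphic principal bundles over $X$ with connected structure group are trivial. So there is a map $g:X\to\mathrm{SO}(d,\C)$ with
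\begin{equation}\label{triv}
\db g+ag=0.
\end{equation}
Since $X\times X$ is Stein, functions and spinors on $X$ have Cauchy kernels, which are holomorphic except for a simple pole on the diagonal.

\begin{lemma}\label{families}
Locally in the parameter $u$, the following holds.
\begin{enumerate}[(a)]
\item A smooth family of gauge fields $a_u$ on $X$ has a smooth family of solutions $g_u$ of \eqref{triv} near $\Sigma$, with values in $\mathrm{GL}(d,\C)$.
\item A smooth family of bordered surfaces is isomorphic to a smooth family of subsurfaces of a fixed $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be the solid Cauchy transform, a right inverse of $\db$ of order $-1$ on compactly supported forms. For (a), use \eqref{triv} to arrange $a_{u_0}=0$, and cut off $a_u$ away from $\Sigma$. For $u$ near $u_0$, solve $g_u+T(a_ug_u)=1$ by a Neumann series. The solution is close to $1$, and it is smooth in all variables by elliptic regularity.

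For (b), let $X$ contain $\Sigma_{u_0}$, and choose a holomorphic immersion $z:X\to\C$ \cite{GN}. Extend the complex structures so that they have Beltrami coefficients $\mu_u$ supported in a fixed compact set, with $\mu_{u_0}=0$. In the same way, in a H\"older norm, solve $\db z_u=\mu_u\partial z_u$ with $z_u=z+T\phi_u$. Near $\Sigma$ the function $z_u$ is $C^1$-close to $z$. Hence $z_u=z\circ\iota_u$ for a unique embedding $\iota_u$ close to the inclusion, and $\iota_u$ is holomorphic on $\Sigma_u$.
\end{proof}

A \emph{solution} is a section $h$ of $K^{1/2}\otimes\C^d$ with $\db h+ah=0$. Let $W(\Sigma,a)\subset V^n$ be the closure of the boundary values of the solutions that are smooth on $\Sigma$. For $a=0$, the next lemma is part of Segal's construction \cite{Seg,Ten17}.

\begin{lemma}\label{lagr}
For bordered $\Sigma$, the space $W(\Sigma,a)$ is a smooth Lagrangian, and it depends smoothly on $(\Sigma,a)$. Boundary values of solutions defined near $\Sigma$ are dense in it.
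\end{lemma}

\begin{proof}
If $k(z,w)$ is a Cauchy kernel for $K^{1/2}$, then $g(z)k(z,w)g(w)^{-1}$ is one for $\db+a$. Let $Cf$ be the interior boundary value of the Cauchy integral of $f\in V^n$. Then $C$ is an idempotent with range $W=W(\Sigma,a)$. For the unit disc with $a=0$ we have $C=\bar P$. In general,
\[
\frac{p'(\theta)^{1/2}p'(\theta')^{1/2}}{p(\theta')-p(\theta)}-\frac1{2\sin\frac12(\theta'-\theta)}
\]
is smooth near the diagonal. So $C-\bar P$ is smoothing by the Plemelj formulas, and it varies smoothly by Lemma \ref{families}.

Since $a$ is skew, $W$ is isotropic by Stokes' theorem. Let $W_0\subset W$ be the closure of the boundary values of solutions defined near $\Sigma$. If $f\in W_0^\perp$, then its Cauchy integral vanishes outside $\Sigma$, and the jump formula gives $f=Cf$. Thus $W\subset W^\perp\subset W_0^\perp\subset W$, and so $W_0=W=W^\perp$.
\end{proof}

We write $\Li(\Sigma,a)\subset\E_n$ for the line of Lemma \ref{vacuum}, and we put $\Li(\Sigma):=\Li(\Sigma,0)$.

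\subsection{Transport of the vacuum}

For a smooth map $\eps:\Sigma\to\g_\C$ we put $\db_a\eps=\db\eps+[a,\eps]$ and
\[
m(\eps,a)=\kappa\int_\Sigma\tr(\partial\eps\wedge a),\qquad R(\eps,a)=Q(\eps|_{\partial\Sigma})+m(\eps,a).
\]
Stokes' theorem and the invariance of the trace give
\[
m(\eps,\db_a\eta)-m(\eta,\db_a\eps)=\kappa\oint\tr(\eps\,d\eta)-m([\eps,\eta],a).
\]
Together with \eqref{comm} this shows
\begin{equation}\label{Rcomm}
[R(\eps,a),R(\eta,a)]=R([\eps,\eta],a)+m(\eps,\db_a\eta)-m(\eta,\db_a\eps).
\end{equation}

\begin{proposition}\label{ward}
For bordered $\Sigma$ there are unique isomorphisms $Z(\Sigma,a):\Li(\Sigma)\to\Li(\Sigma,a)$, smooth in $a$, such that $Z(\Sigma,0)$ is the identity and
\begin{equation}\label{wardeq}
\partial_uZ(\Sigma,a_u)=R(\eps,a_u)Z(\Sigma,a_u)\qquad\text{whenever}\qquad\partial_ua_u=-\db_{a_u}\eps.
\end{equation}
They depend smoothly on $(\Sigma,a)$, and are multiplicative under disjoint unions.
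\end{proposition}

\begin{proof}
Suppose first that $\db_a\eps=0$. Multiplication by $\eps$ preserves solutions, so $R(\eps,a)$ acts on $\Li(\Sigma,a)$ by a scalar. By \eqref{Rcomm}, this scalar is a character of the Lie algebra $\ker\db_a$. By \eqref{triv}, that Lie algebra is isomorphic to $\g_\C\otimes\mathcal O(\Sigma)$, where $\mathcal O(\Sigma)$ denotes the holomorphic functions that are smooth up to the boundary. It is therefore perfect, and we conclude that
\begin{equation}\label{stab}
\db_a\eps=0\quad\Longrightarrow\quad R(\eps,a)\Li(\Sigma,a)=0.
\end{equation}

Now let $a_u$ be a smooth family, and let $g_u$ be as in Lemma \ref{families}. The skew part $\eps_u$ of $(\partial_ug_u)g_u^{-1}$ satisfies $\partial_ua_u=-\db_{a_u}\eps_u$. For a section $s$ of the line bundle $\Li(\Sigma,a_u)$, we put
\[
\nabla_us=\partial_us-R(\eps_u,a_u)s.
\]
By \eqref{stab}, this does not depend on the choice of $\eps_u$. Any solution $h$ near $\Sigma$ for $a_{u_0}$ extends to the family of solutions $h_u=g_ug_{u_0}^{-1}h$, and $\partial_uh_u-\eps_uh_u$ is again a solution. Differentiating $\psi(h_u)s=0$ gives
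\[
\psi(h_u)\partial_us=-\psi(\eps_uh_u)s=\psi(h_u)Q(\eps_u)s.
\]
Hence $\nabla_us\in\Li(\Sigma,a_u)$, and $\nabla$ is a connection.

For a two-parameter family, \eqref{Rcomm} gives $[\nabla_1,\nabla_2]=-R(\zeta,a)$, where $\zeta=\partial_1\eps_2-\partial_2\eps_1-[\eps_1,\eps_2]$. The equality $\partial_1\partial_2a=\partial_2\partial_1a$ says that $\db_a\zeta=0$. So $\nabla$ is flat by \eqref{stab}. We define $Z(\Sigma,a)$ as the parallel transport along $u\mapsto ua$, $0\leq u\leq1$. By flatness it is parallel along every family, which is \eqref{wardeq}. Uniqueness and multiplicativity follow from this description. So does smoothness, because all coefficients depend smoothly on $(\Sigma,a)$.
\end{proof}

For a real gauge field $A\in\Omega^1(\Sigma,\g)$ we use the normalization
\[
\hat Z(\Sigma,A)=\exp\Big(\frac\kappa2\int_\Sigma\tr(A^{1,0}\wedge A^{0,1})\Big)Z(\Sigma,A^{0,1}).
\]
If $\partial_uA=-d\eps-[A,\eps]$ with $\eps:\Sigma\to\g$, then the integral has derivative $\int\tr(\db\eps\wedge A^{1,0}-\partial\eps\wedge A^{0,1})$. Hence \eqref{wardeq} becomes
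\begin{equation}\label{wardreal}
\partial_u\hat Z=\Big(Q(\eps|_{\partial\Sigma})+\frac\kappa2\int_\Sigma\tr(d\eps\wedge A)\Big)\hat Z.
\end{equation}

\subsection{Gluing along circles}

Let $c$ be an embedded circle in the interior of $\Sigma$, parametrized together with an isomorphism to the bounding spin structure. Let $\Sigma^c$ be the surface cut along $c$. We parametrize its two new boundary circles by $c$ and $c\circ r$, in such a way that a spinor on $\Sigma$ has boundary values $(f,f^r)$ there. We place them next to each other in the order, and write $\bb_c:\E_{n+2}\to\E_n$ for the contraction of these two factors with $\bb$. Since $\bb$ is even, their position is immaterial, and contractions along disjoint circles commute.

\begin{proposition}\label{circle}
If $\Sigma$ is bordered, then $\bb_c$ restricts to isomorphisms $\Li(\Sigma^c,a)\to\Li(\Sigma,a)$, and
\[
\bb_c\circ Z(\Sigma^c,a)=Z(\Sigma,a)\circ\bb_c.
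\]
\end{proposition}

\begin{proof}
By \eqref{pairing} we have $\bb_c\psi(f,f^r,g)=\psi(g)\bb_c$. Solutions on $\Sigma$ restrict to $\Sigma^c$, so $\bb_c$ maps $\Li(\Sigma^c,a)$ into $\Li(\Sigma,a)$.

Suppose that $\bb_cZ=0$ for a non-zero $Z\in\Li(\Sigma^c,a)$. Cauchy integrals over $c$ give solutions on $\Sigma^c$ with any prescribed smooth jump. So every smooth $y\in V^{n+2}$ is the sum of an element $(f,f^r,g)$ and a smooth element of $W(\Sigma^c,a)$. We claim that $\bb_c\psi(y_1)\cdots\psi(y_m)Z=0$ for all smooth $y_j$. This follows by induction on $m$: decompose $y_1$, move the first summand to the left through $\bb_c$, and anticommute the second to the right until it annihilates $Z$. The vectors $\psi(y_1)\cdots\psi(y_m)Z$ span a dense subspace of $\E_{n+2}$ by Section \ref{rigging}. This contradicts $\bb_c\neq0$.

For $\eps$ defined on $\Sigma$, the term $m(\eps,a)$ is the same for $\Sigma$ and $\Sigma^c$, and the two new terms in $Q$ cancel by \eqref{pairing}. So both sides of the asserted equation satisfy \eqref{wardeq} on $\Sigma$, and they agree at $a=0$.
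\end{proof}

\section{Gluing along intervals}\label{s4}

This section contains the analytic core of the article. We show that enlarging a surface along half of a boundary circle acts by a bounded operator from the algebra $N$, and that this operator does not depend on the rest of the surface.

\subsection{Fusion configurations}

\begin{definition}\label{config}
A \emph{fusion configuration} consists of connected bordered surfaces $\Sigma=\Sigma_1\cup\Sigma_2$ such that $D=\Sigma_1\cap\Sigma_2$ is a disc. Each of $\Sigma,\Sigma_1,\Sigma_2,D$ has a distinguished boundary circle, parametrized by $p,p_1,p_2,p_D$, respectively. The other boundary circles of $\Sigma$ are the $k$ other circles of $\Sigma_1$ and the $l$ other circles of $\Sigma_2$. We require the following, including the spin lifts:
\begin{enumerate}[(i)]
\item $p=p_1$ on $[0,\pi]$, and $p=p_2$ on $[\pi,2\pi]$.
\item There are proper closed arcs $A_1,A_2\subset S^1$, containing $[\pi,2\pi]$ and $[0,\pi]$ in their respective interiors, such that $p_i=p_D$ on $A_i$ and $\partial\Sigma_i\cap\partial D=p_D(A_i)$.
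\end{enumerate}
\end{definition}

Such a configuration arises by thickening any separating arc in $\Sigma$ from $p(0)$ to $p(\pi)$. We order the circles so that the vacuum vectors of $\Sigma_1$, $\Sigma_2$ and $\Sigma$ lie in $\F_k\otimes\F$, $\F\otimes\F_l$ and $\F_k\otimes\F\otimes\F_l$.

\begin{lemma}\label{cyclic}
Every non-zero $Z\in\Li(D,a)$ is cyclic for $N'$.
\end{lemma}

\begin{proof}
By \eqref{triv} and the uniqueness theorem for Hardy spaces, no non-zero element of $W=W(D,a)$ vanishes on an arc. So the functions supported in $(\pi,2\pi)$ project onto a dense subspace of $\bar W$. The space $\F$ is the Fock space of $\bar W$ with vacuum $Z$. By induction on the degree, $Z$ is cyclic for the algebra generated by the $\psi(f)$ with such $f$. Since $Z$ is homogeneous, we may replace $\psi(f)$ by $\psi(f)\Pi$.
\end{proof}

\begin{theorem}\label{interval}
For every fusion configuration there is a unique isomorphism
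\[
\mu:\Li(\Sigma_1)\otimes\Li(D)^{-1}\otimes\Li(\Sigma_2)\to\Li(\Sigma)
\]
with the following property. Let $s=\mu(s_1\otimes s_D^{-1}\otimes s_2)$, and let $a$ be any gauge field on $\Sigma$. Then there is a unique bounded operator $x:\F\to\F_k\otimes\F$ that intertwines the actions of $N'$ and satisfies
\[
x\,Z(D,a)s_D=Z(\Sigma_1,a)s_1.
\]
Moreover,
\[
(x\otimes1)\,Z(\Sigma_2,a)s_2=Z(\Sigma,a)s.
\]
\end{theorem}

The operator $x$ is unique by Lemma \ref{cyclic}. The case $a=0$ then determines $s$, and shows that it is linear in $s_1$, $s_D^{-1}$ and $s_2$. So it suffices to fix non-zero $s_1,s_D,s_2$, and to find a non-zero $s$, independent of $a$, for which $x$ exists and satisfies both equations. The next two subsections do this.

\subsection{The case of a disc}\label{disc}

\begin{proof}[Proof of Theorem \ref{interval} when $\Sigma_1$ is a disc]
We first choose a smooth family of discs $D_t\subset\Sigma_1$, $0\leq t\leq1$, with parametrizations $q_t$. It runs from $(D,p_D)$ to $(\Sigma_1,p_1)$, it is constant on $A_1$, and $\partial_tq_t$ never points inwards. To obtain it, note that near the ends of $A_1$ the curves $\partial D$ and $\partial\Sigma_1$ are graphs over each other. So there is a vector field transverse to both. Removing the two cusps of $\Sigma_1\setminus D$ along flow lines leaves a rectangle, over which we extend the field so that all flow lines cross from $\partial D$ to $\partial\Sigma_1$. Following the flow for the fraction $t$ of the crossing time gives $\partial D_t$. Interpolating linearly between the two parametrizations gives $q_t$.

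Put $\Sigma_t'=D_t\cup\Sigma_2$, a family that runs from $\Sigma_2$ to $\Sigma$. Write $\partial_tq_t=v\,q_t'$ with a complex function $v$. Then $f=-\operatorname{Im}v$ is non-negative, and $v$ is supported in a compact subset of $(0,\pi)$. If $h$ is a fixed solution, then the chain rule shows that its boundary values satisfy $\partial_th=Bh$, where
\[
B=v\partial_\theta+\tfrac12v'-2if\,a(q_t').
\]
This is the same operator for $D_t$ and for $\Sigma_t'$. Let $Z_t$ be a nowhere vanishing smooth section of the vacuum lines of either family. Differentiating $\psi(h)Z_t=0$ shows that $\partial_tZ_t-Q(B)Z_t$ is annihilated by $\psi(h)$. By Lemma \ref{lagr}, there is thus a smooth scalar $c$ with
\begin{equation}\label{evol}
\partial_tZ_t=(Q(B)+c)Z_t.
\end{equation}
For $a=0$ we can rescale $Z_t$ so that $c=0$. This gives nowhere vanishing sections $\sigma_t\in\Li(D_t)$ and $\sigma_t'\in\Li(\Sigma_t')$ with $\sigma_0=s_D$ and $\sigma_0'=s_2$. By linearity we may assume $s_1=\sigma_1$, and we put $s=\sigma_1'$.

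We claim that the sections $Z(D_t,a)\sigma_t$ and $Z(\Sigma_t',a)\sigma_t'$ satisfy \eqref{evol} with the \emph{same} scalar $c$. To see this, replace $a$ by $ua$, so that $B$ and $c$ depend on $(t,u)$. Locally in $u$, choose $\eps$ on a neighbourhood of $\Sigma$ with $\db_{ua}\eps=-a$. Let $\eps_t$ be its boundary value at time $t$. Then
\[
\partial_t\eps_t+[\eps_t,B]=2if\,(\db_{ua}\eps)(q_t')=\partial_uB.
\]
We compute $\partial_u\partial_tZ=\partial_t\partial_uZ$ from \eqref{evol} and \eqref{wardeq}. By \eqref{comm} and the last equation, all terms in $Q$ cancel, and we obtain
\[
\partial_uc=\partial_tm(\eps,ua)+\omega(\eps_t,B).
\]
The first term is the same for both families, because $\Sigma_t'\setminus D_t$ does not depend on $t$. The second is the same because $\omega$ is local. Both scalars vanish at $u=0$, so the claim follows.

Now put $u=1$ and $\xi_t=Z(D_t,a)\sigma_t$. Expand $Z(\Sigma_t',a)\sigma_t'=\sum_T\xi_t^T\otimes e_T$ in the basis of $\F_l$. Then $\xi_t$ and all $\xi_t^T$ solve one and the same equation \eqref{evol} in $\E_1$. By Lemma \ref{energy} and Gr\"onwall's inequality, there is a constant $C$ such that every solution $\zeta_t$ satisfies $\|\zeta_1\|\leq C\|\zeta_0\|$.

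Let $\mathfrak B$ be the unital $*$-algebra generated by the $\psi(g)\Pi$ with $g$ smooth and supported in $(\pi,2\pi)$. Its elements commute with $Q(B)$. So for $y\in\mathfrak B$ we get
\[
\|y\xi_1\|\leq C\|y\xi_0\|,\qquad\|y\xi_1-\xi_1^T\|\leq C\|y\xi_0-\xi_0^T\|.
\]
By Lemma \ref{cyclic} and the first inequality, $y\xi_0\mapsto y\xi_1$ extends to a bounded operator $x$ on $\F$. It commutes with $\mathfrak B$, so $x\in N$. Letting $y\xi_0\to\xi_0^T$ in the second inequality gives $x\xi_0^T=\xi_1^T$. These are the two required equations.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{interval}]
Choose an analytic circle $c$ in $\Sigma_1\setminus D$ that, together with the distinguished boundary circle, bounds an annulus $D^\circ\supset D$. Its spin structure is the bounding one. Cutting along $c$ gives
\[
\Sigma_1=Y\cup D^\circ,\qquad\Sigma=Y\cup\Sigma^\circ,\qquad\text{where }\Sigma^\circ=D^\circ\cup\Sigma_2.
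\]
Replace $Y$ by a disc $E$, with the same boundary parametrization, and extend $a|_{\Sigma^\circ}$ over $E$. This gives a fusion configuration with $E\cup D^\circ$ in place of $\Sigma_1$, to which Section \ref{disc} applies.

Put $\xi=Z(D,a)s_D$ and $\xi'=Z(\Sigma_2,a)s_2$. Given $t_D\in\Li(D^\circ)$, $t\in\Li(\Sigma^\circ)$ and $w\in\E_1$, we define
\[
\zeta(w)=\bb_c\big(w\otimes Z(D^\circ,a)t_D\big),\qquad\zeta'(w)=\bb_c\big(w\otimes Z(\Sigma^\circ,a)t\big).
\]
We call $w$ \emph{realizable} if there is $x(w)\in N$ with $x(w)\xi=\zeta(w)$ and $(x(w)\otimes1)\xi'=\zeta'(w)$. The operator $x(w)$ is then unique, and linear in $w$. Fix $0\neq s_E\in\Li(E)$. By Section \ref{disc} and Proposition \ref{circle}, we can choose non-zero $t_D$ and $t$, independently of $a$, such that $z_\emptyset:=Z(E,a)s_E$ is realizable. We will show that all $w\in\E_1$ are realizable, with a continuous bound.

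Let $h$ be a solution on $\Sigma^\circ$, and write its boundary value at the cut as $f^r$. Let $h_1$ and $h_D$ be its boundary values along $p_1$ and $p_D$, restricted to $(0,\pi)$ and extended by zero. Let $h'$ be its boundary value on the part of $\partial\Sigma_2$ outside $p_2((0,\pi))$. This is also the part of $\partial\Sigma$ outside $p((0,\pi))$. The relation \eqref{pairing} and the vacuum equations on $\Sigma^\circ$ and on $\Sigma_2$ give
\[
\zeta'(\psi(f)w)=\psi(h_1+h')\zeta'(w),\qquad\psi(h_D+h')\xi'=0.
\]
For $x\in N$ we have $\psi(h')(x\otimes1)=(\Pi x\Pi\otimes1)\psi(h')$. The same three equations hold for $D^\circ$ and $D$, with the same $h_1$ and $h_D$, but with a different $h'$. Therefore, if $w$ is realizable, then so is $\psi(f)w$, with
\begin{equation}\label{insert}
x(\psi(f)w)=\psi(h_1)\,x(w)-\Pi x(w)\Pi\,\psi(h_D).
\end{equation}

Let $(e_i')$ and $(z_S)$ be given by Lemma \ref{vacuum}(b) for the vector $z_\emptyset$. The Cauchy integral over $c$, taken in $E\cup\Sigma^\circ$, splits $e_i'=f_i^++f_i$. Here $f_i^+=Ce_i'\in W(E,a)$, and $f_i$ comes from a solution $h$ on $\Sigma^\circ$ as above. The norms of $h_1$ and $h_D$ are bounded uniformly in $i$, because $c$ is disjoint from both arcs. The sums $\sum_j|(f_i^+,e_j')|$ are also bounded uniformly in $i$, because $C-\bar P$ is smoothing and $\bar Pe_i'=0$ for all but finitely many $i$. For $S=\{i\}\cup S'$ with $i=\min S$, the Clifford relations give
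\[
z_S=2^{-1/2}\psi(f_i)z_{S'}+\sum_{j\in S'}\pm(f_i^+,e_j')\,z_{S'\setminus\{j\}}.
\]
By \eqref{insert} and induction on $|S|$, every $z_S$ is realizable, and there is a constant $K$ with $\|x(z_S)\|\leq K^{|S|}\|x(z_\emptyset)\|$. We have $K^{|S|}\leq w_S^j$ as soon as $2^j\geq K$. By Lemma \ref{vacuum}(b), the map $w\mapsto x(w)$ thus extends to a continuous linear map from $\E_1$ to $N$ with its norm topology. Since $\zeta$ and $\zeta'$ are continuous, every $w\in\E_1$ is realizable.

Finally, by Proposition \ref{circle} there is $s_Y\in\Li(Y)$ with $\bb_c(s_Y\otimes t_D)=s_1$. We put $s=\bb_c(s_Y\otimes t)$, which is non-zero and independent of $a$. Expand $Z(Y,a)s_Y=\sum_Te_T\otimes v_T$ in $\F_k\otimes\F$. This vector lies in $\E_{k+1}$, so $\sum_T\|v_T\|_j<\infty$ for all $j$. Hence $x=\sum_Te_T\otimes x(v_T)$ converges in norm. By Proposition \ref{circle}, it satisfies both equations of the theorem.
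\end{proof}

\section{The conformal connection}\label{s5}

We now return to the string manifold $M$. We recall the required facts about string connections and the spinor bundle, define the conformal connection, and prove the main result.

\subsection{String connections and the spinor bundle}\label{recall}

Let $\mathbb A$ be the Levi-Civita connection on $\Spin(M)$. The geometric string structure contains a bundle gerbe $\mathcal S$ with connection on $\Spin(M)$. Its transgression $S\to L\Spin(M)$ is a spin structure on $LM$ with a fusion product $\lambda$. The structure group $\LG$ is the transgression of the basic gerbe on $G$, and it is identified with a group of implementers on $\F$ \cite[\S4.4]{KW}, \cite{KWimp,WalSpin}. We write $U$ for this representation. The Lie algebra of $\LG$ consists of the operators $Q(\eps)+i\R$, $\eps\in L\g$, whose closures generate the one-parameter subgroups. The group $LG$ is perfect \cite[Proposition 3.4.1]{PS}.

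We use the following properties of transgression \cite{WalTr,BW} and of string connections \cite[\S3]{WalCS}, \cite{WalSpin}.
\begin{enumerate}[(S1)]
\item The fibre $S_\varphi$ is the set of isomorphism classes of trivializations of $\varphi^*\mathcal S$. For $\Phi:\Sigma\to\Spin(M)$, a trivialization of $\Phi^*\mathcal S$ has a 2-form $\rho$, and restricts to an element $t$ of the tensor product of the fibres of $S$ over the boundary loops. We normalize $\rho$, with imaginary values, so that the surface holonomy is $\hol(\Phi)=t\cdot\exp\int_\Sigma\rho$. It is independent of the trivialization and smooth in $\Phi$.
\item A diffeomorphism $\vartheta$ of $S^1$ acts on $S$ and on $\LG$ by pullback $\vartheta^*$, compatibly with the group structure and the action. It acts on the centre $\U(1)$ by the identity if it preserves the orientation, and by inversion otherwise.
\item Suppose that $\mathcal S$ is trivialized along three paths $\varphi_1,\varphi_2,\varphi_3$, compatibly at their two common endpoints. Then the induced elements $t_{ij}\in S_{\varphi_i\cup\varphi_j}$ satisfy $\lambda(t_{12},t_{23})=t_{13}$.
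\item For $g:\Sigma\to G$, the holonomy $\hol(\Phi g)$ is the product of $\hol(\Phi)$, the holonomy of the basic gerbe along $g$, and the exponential of a fixed multiple of $\int_\Sigma\tr(\Phi^*\mathbb A\wedge dg\,g^{-1})$. The derivative of the second factor at $g=1$ in the direction $\eps$ is the horizontal lift of $\eps|_{\partial\Sigma}$.
\end{enumerate}
The constant in (S4) will be determined below, so the sign conventions of these sources do not affect the argument.

The spinor bundle is $\F(LM)=S\times_{\LG}\F$ \cite{KWfock}. Each $t\in S$ gives a unitary $\nu_t:[t,v]\mapsto v$ from a fibre to $\F$, which respects Clifford multiplication. Let $\beta_i$ be paths with sitting instants and common endpoints, and let $\varphi_i$ be lifts of the same kind. We abbreviate $\F_{ij}=\F(LM)_{\beta_i\cup\beta_j}$ and $\chi_{ijk}=\chi_{\beta_i,\beta_j,\beta_k}$. The lift $\varphi_i$ identifies $\mathcal N_{\beta_i}$ with $N$, and $\nu_{t_{ij}}$ is then an isomorphism of bimodules for each $t_{ij}\in S_{\varphi_i\cup\varphi_j}$. The theorem of Kristel and Waldorf \cite[Theorem 5.3.1]{KW} states that
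\begin{equation}\label{KWchi}
\nu_{t_{13}}\circ\chi_{123}=\chi\circ(\nu_{t_{12}}\boxtimes\nu_{t_{23}})\qquad\text{whenever }\lambda(t_{12},t_{23})=t_{13},
\end{equation}
where $\chi:\F\boxtimes_N\F\to\F$ is the unitor of the standard form.

We need two further structures on $\F(LM)$. The first is a pairing between the fibres over $\gamma$ and $\gamma\circ r$, defined by
\[
\bb([t,v]\otimes[r^*t,w])=\bb(v\otimes w).
\]
To see that it is well defined, note that $\bb\circ(U(\tilde g)\otimes U(r^*\tilde g))$ satisfies the first relation in \eqref{pairing}. So it is a multiple of $\bb$. The factor is a character of $\LG$ that is trivial on the centre by (S2), and hence it is trivial.

For the second, let $\vartheta$ be an orientation-preserving diffeomorphism of $S^1$ with a spin lift. It acts on $V$ by $f\mapsto(f\circ\vartheta)\sqrt{\vartheta'}$. This map has an implementer $U_\vartheta$, by Lemma \ref{lagr} for the reparametrized disc. It is even because the group of such $\vartheta$ is connected. Conjugation by $U_\vartheta$ and pullback along $\vartheta$ are automorphisms of $\LG$ that differ by a character of $LG$, so they coincide. We thus obtain unitaries
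\[
\hat U_\vartheta:\F(LM)_\gamma\to\F(LM)_{\gamma\circ\vartheta},\qquad[t,v]\mapsto[\vartheta^*t,U_\vartheta v].
\]

\subsection{Construction of the connection}\label{construction}

Let $\Sigma$ be bordered and let $\Gamma:\Sigma\to M$ be smooth. Since $G$ is 2-connected, $\Gamma$ has a lift $\Phi:\Sigma\to\Spin(M)$, and the group $C^\infty(\Sigma,G)$ is connected.

\begin{proposition}\label{gauge}
The linear map
\[
\V(\Sigma,\Gamma):\Li(\Sigma)\to\bigotimes_{i=1}^n\F(LM)_{\gamma_i},\qquad s\mapsto[\hol(\Phi),\hat Z(\Sigma,\Phi^*\mathbb A)s]
\]
is independent of $\Phi$.
\end{proposition}

\begin{proof}
Put $A=\Phi^*\mathbb A$. The lift $\Phi g^{-1}$ has the gauge field $g\cdot A=gAg^{-1}-dg\,g^{-1}$. Write
\[
\hol(\Phi g^{-1})=\hol(\Phi)\,u(g,A)^{-1}.
\]
By (S4), $u(g,A)$ depends only on $g$ and $A$. It lies over $g|_{\partial\Sigma}$, in the product of $n$ copies of $\LG$ with their centres identified. By definition,
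\begin{equation}\label{cocycle}
u(hg,A)=u(h,g\cdot A)\,u(g,A).
\end{equation}
Again by (S4), its derivative at $g=1$ in the direction $\eps$ has the form
\[
\dot u(\eps,A)=Q(\eps|_{\partial\Sigma})+\ell(\eps|_{\partial\Sigma})+\kappa'\int_\Sigma\tr(d\eps\wedge A),
\]
with a linear functional $\ell$ and a constant $\kappa'$. Let $X_\eps$ denote the derivative in the direction $-d\eps-[A,\eps]$. Differentiating \eqref{cocycle} twice gives
\[
[\dot u(\eps,A),\dot u(\eta,A)]+X_\eta\dot u(\eps,A)-X_\eps\dot u(\eta,A)=\dot u([\eps,\eta],A).
\]
By \eqref{comm} and Stokes' theorem, this is the equation
\[
(\kappa-2\kappa')\oint\tr(\eps\,d\eta)=\ell([\eps,\eta]|_{\partial\Sigma}).
\]
Taking $\eps$ and $\eta$ with values in one line of $\g$ shows that $\kappa'=\kappa/2$. Then $\ell$ vanishes on commutators, so $\ell=0$.

Thus $\dot u(\eps,A)$ is the operator in \eqref{wardreal}. For $g_\tau=e^{\tau\eps}$, equations \eqref{wardreal} and \eqref{cocycle} show that $U(u(g_\tau,A))^{-1}\hat Z(\Sigma,g_\tau\cdot A)s$ has derivative zero. Exponentials generate $C^\infty(\Sigma,G)$. Hence $\hat Z(\Sigma,g\cdot A)=U(u(g,A))\hat Z(\Sigma,A)$ for all $g$, which is the claim.
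\end{proof}

The image of $\V(\Sigma,\Gamma)$ lies in the projective tensor product of the fibres, where the contractions $\bb_c$ are defined. If $c$ is a circle in a bordered surface $\Sigma$, then
\begin{equation}\label{glue}
\bb_c\circ\V(\Sigma^c,\Gamma)=\V(\Sigma,\Gamma)\circ\bb_c.
\end{equation}
Indeed, choose $\Phi$ and a trivialization of $\Phi^*\mathcal S$ on $\Sigma$. They induce elements $t$ and $r^*t$ over the two new circles. The integrals in $\hol(\Phi)$ and $\hat Z$ do not change under cutting, so \eqref{glue} reduces to Proposition \ref{circle}.

Now let $\Sigma$ be arbitrary. Consider the finite systems $\mathcal C$ of disjoint circles for which the cut surface $\Sigma^{\mathcal C}$ is bordered. For $\mathcal C\subset\mathcal C'$, contraction gives an isomorphism $\Li(\Sigma^{\mathcal C'})\to\Li(\Sigma^{\mathcal C})$, compatibly with composition. Any finitely many systems are all disjoint from some further system $\mathcal C_0$, made of small circles. Comparing each $\mathcal C$ with $\mathcal C_0$ through $\mathcal C\cup\mathcal C_0$ shows that these isomorphisms identify all the lines $\Li(\Sigma^{\mathcal C})$ consistently. We call the resulting line $\Li(\Sigma)$. We define $\V(\Sigma,\Gamma)$ by contracting $\V(\Sigma^{\mathcal C},\Gamma)$ along all circles of $\mathcal C$. By \eqref{glue}, it is independent of $\mathcal C$. We call $\V$ the \emph{conformal connection} on the spinor bundle.

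\subsection{Fusion of vacuum vectors}

Consider a fusion configuration and a smooth map $\Gamma:\Sigma\to M$ such that $\Gamma\circ p$ is constant near $0$ and $\pi$. We obtain four paths on $[0,\pi]$ with sitting instants and common endpoints:
\[
\beta_1=\Gamma\circ p_1,\qquad\beta_2=\Gamma\circ p_D,\qquad\beta_3=\Gamma\circ p_D\circ r,\qquad\beta_4=\Gamma\circ p_2\circ r.
\]
The fibres over the distinguished loops of $\Sigma_1$, $D$, $\Sigma_2$ and $\Sigma$ are $\F_{13}$, $\F_{23}$, $\F_{24}$ and $\F_{14}$. We write $\mathcal H$ for the tensor product of the fibres over the other boundary loops of $\Sigma_1$. The main result of this article is the following.

\begin{theorem}\label{main}
Let $M$ be a Riemannian spin manifold of dimension $d\geq5$ with a geometric string structure. The maps $\V(\Sigma,\Gamma)$ have the following properties.
\begin{enumerate}[(a)]
\item \emph{Vacuum.} If $\Sigma$ is bordered, then $\V(\Sigma,\Gamma)$ is an isomorphism onto the line annihilated by Clifford multiplication with the boundary values of the holomorphic sections of $K^{1/2}\otimes\Gamma^*TM_\C$.
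\item \emph{Smoothness.} In a smooth family $(\Sigma_u,\Gamma_u)$, the lines $\Li(\Sigma_u)$ form a smooth line bundle. The image of a smooth section is locally of the form $[t(u),v(u)]$, where $t$ is a smooth section of $S^{\otimes n}$ along a lift of the boundary loops, and $v$ is a smooth map into $\E_n$.
\item \emph{Reparametrization.} If $\Sigma^\vartheta$ arises from $\Sigma$ by composing a boundary parametrization with $\vartheta$, then $U_\vartheta$ maps $\Li(\Sigma)$ onto $\Li(\Sigma^\vartheta)$, and
\[
\V(\Sigma^\vartheta,\Gamma)\circ U_\vartheta=\hat U_\vartheta\circ\V(\Sigma,\Gamma).
\]
\item \emph{Gluing along circles.} $\V$ takes disjoint unions to tensor products, and \eqref{glue} holds for all surfaces.
\item \emph{Gluing along intervals.} In the situation above, let $s=\mu(s_1\otimes s_D^{-1}\otimes s_2)$, where $\mu$ is the isomorphism of Theorem \ref{interval}, which does not depend on $M$ or $\Gamma$. There is a unique bounded map $x:\F_{23}\to\mathcal H\otimes\F_{13}$ of right $\mathcal N_{\beta_3}$-modules with $x\,\V(D,\Gamma)s_D=\V(\Sigma_1,\Gamma)s_1$. The composite
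\[
\F_{24}\xrightarrow{\ \chi_{234}^{-1}\ }\F_{23}\boxtimes\F_{34}\xrightarrow{\ x\boxtimes1\ }\mathcal H\otimes(\F_{13}\boxtimes\F_{34})\xrightarrow{\ 1\otimes\chi_{134}\ }\mathcal H\otimes\F_{14},
\]
tensored with the identity on the other fibres of $\Sigma_2$, sends $\V(\Sigma_2,\Gamma)s_2$ to $\V(\Sigma,\Gamma)s$.
\end{enumerate}
\end{theorem}

\begin{proof}
A lift $\Phi$ identifies the holomorphic sections in (a) with the solutions for $a=(\Phi^*\mathbb A)^{0,1}$. So (a) follows from Proposition \ref{ward}. For (b), choose $\Phi_u$ smoothly, locally in $u$, and use (S1), Lemmas \ref{vacuum} and \ref{lagr}, and Proposition \ref{ward}. Closed components are cut first. Part (d) follows from Proposition \ref{ward} and Section \ref{construction}.

For (c) we may assume by (d) that $\Sigma$ is bordered. The operator $U_\vartheta$ maps $\Li(\Sigma,a)$ onto $\Li(\Sigma^\vartheta,a)$ for every $a$. The automorphism $\vartheta^*$ of $\LG$ sends $Q(\eps)$ to $Q(\eps\circ\vartheta)$ plus a scalar. This scalar vanishes on commutators, because $\oint\tr(\eps\,d\eta)$ is invariant under $\vartheta$. So it vanishes, and $U_\vartheta$ intertwines the equations \eqref{wardeq} for $\Sigma$ and $\Sigma^\vartheta$. Hence $Z(\Sigma^\vartheta,a)U_\vartheta=U_\vartheta Z(\Sigma,a)$. By (S1), the holonomy for $\Sigma^\vartheta$ is $\vartheta^*\hol(\Phi)$. This proves (c).

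For (e), choose the lift $\Phi$ so that $\Phi\circ p$ is constant near $0$ and $\pi$. Put $A=\Phi^*\mathbb A$ and $a=A^{0,1}$. Choose one trivialization of $\Phi^*\mathcal S$ over all of $\Sigma$, with 2-form $\rho$. It induces elements $t_{ij}$ over the loops formed by the four lifted paths, and elements over the other boundary loops. We use them to identify all fibres with $\F$.

By (S3) we have $\lambda(t_{23},t_{34})=t_{24}$ and $\lambda(t_{13},t_{34})=t_{14}$. So by \eqref{KWchi}, both $\chi_{234}$ and $\chi_{134}$ become $\chi$. The right module maps become the operators $\F\to\F_k\otimes\F$ that intertwine $N'$, and their components lie in $N$. Since $\chi$ is a map of left $N$-modules, we have $\chi(y\boxtimes1)\chi^{-1}=y$ for $y\in N$. Thus the composite in (e) becomes the operator $x$ itself.

For each of the four surfaces $\Sigma'$, the map $\V(\Sigma',\Gamma)$ becomes
\[
\exp\Big(\int_{\Sigma'}\varrho\Big)Z(\Sigma',a),\qquad\text{where }\varrho=\rho+\tfrac\kappa2\tr(A^{1,0}\wedge A^{0,1}).
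\]
The form $\varrho$ is defined on all of $\Sigma$, so $\int_{\Sigma_1}\varrho-\int_D\varrho+\int_{\Sigma_2}\varrho=\int_\Sigma\varrho$. Hence (e) holds with $x$ equal to $\exp(\int_{\Sigma_1\setminus D}\varrho)$ times the operator of Theorem \ref{interval}.
\end{proof}

We use the pairing $\bb$ to regard a boundary circle, with the reversed parametrization, as incoming. The theorem then has the following consequence.

\begin{corollary}
A conformal spin cylinder $(\Sigma,\Gamma)$ from a loop $\gamma_0$ to a loop $\gamma_1$, together with a non-zero element of $\Li(\Sigma)$, determines a non-zero trace class operator $\F(LM)_{\gamma_0}\to\F(LM)_{\gamma_1}$. Gluing cylinders corresponds to composing these operators. If a pair of pants is divided into two cylinders by a fusion configuration as in Theorem \ref{main}(e), then its vacuum vector is obtained from these two operators by the Connes fusion product, relative to the vacuum vector of the overlap.
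\end{corollary}

\begin{proof}
An element of $\E_2$ has absolutely summable matrix entries, so it defines a trace class operator. The other claims are parts (a), (d) and (e) of Theorem \ref{main}.
\end{proof}

\begin{remark}
The string condition in Theorem \ref{main} cannot be dropped, since the fusion product in (e) exists only on string manifolds \cite[Theorem B]{Lud}. On the other hand, the proof uses $TM$ only through the principal bundle $\Spin(M)$ and its connection. It applies equally to any spin vector bundle of rank at least five with a connection and a geometric string structure. In particular, it covers string manifolds of dimension less than five after adding a trivial bundle to $TM$.
\end{remark}

\end{document}
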